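\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathrm M}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{On directional maximal operators beyond lacunarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $N$ directions on a curve in $\R^n$ that meets each hyperplane a bounded number of times. We prove that the maximal operator over segments of all lengths in these directions has $L^2$ norm at most a power of $\log N$. The curve need not be smooth or algebraic, and no curvature condition is imposed. Up to the value of the exponent, this confirms an expectation of Christ, Duoandikoetxea and Rubio de Francia from 1986. The proof compares each average with a strong maximal function in a basis that depends on the frequency.

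We also show that the maximal Hilbert transform along a grid of $N$ directions in $\R^n$ has norm at least $c(\log N)^{1-1/n}$ on every $L^p$. Hence, for $n\ge3$, the rate $\sqrt{\log N}$ of the lacunary theory fails for general sets at every exponent.
\end{abstract}
\maketitle

\section{Introduction}

Fix $n\ge2$. To a nonzero vector $v\in\R^n$ we attach the operators
\[
\M_vf(x)=\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+tv)|\dd t,\qquad
H_vf(x)=\mathrm{p.v.}\int_\R f(x+tv)\frac{\mathrm dt}t ,
\]
neither of which depends on the length of $v$. For a finite set of directions $O$ we write $\M_Of=\max_{v\in O}\M_vf$ and $H_Of=\max_{v\in O}|H_vf|$.

Call a set $\Omega\subset S^{n-1}$ \emph{$D$-crossing} if it can be linearly ordered so that, for every $\xi\in\R^n$, the set $\{\omega\in\Omega:\xi\cdot\omega>0\}$ is a union of at most $D$ intervals of the order. A continuous curve that meets every hyperplane through the origin at most $D-1$ times is $D$-crossing. Our main result is that this condition alone controls the averages at all lengths.

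\begin{theorem}\label{th:main}
Let $\Omega\subset S^{n-1}$ be $D$-crossing. Then for all $N\ge2$
\begin{equation}\label{eq:main}
\sup_{\substack{O\subset\Omega\\ \#O\le N}}\|\M_O\|_{L^2(\R^n)\to L^2(\R^n)}\le C_n(2+\log_2N)^{3nD}.
\end{equation}
The constant $C_n$ depends only on the dimension.
\end{theorem}

The points of $O$ may be distributed along $\Omega$ in any way. For example, the directions of the vectors $(1,t,g(t))$ form a $2$-crossing set for \emph{every} convex function $g$. Every real algebraic curve is a finite union of $D$-crossing arcs, with $D$ and the number of arcs bounded in terms of $n$ and the degree. Corollary~\ref{cor:Lp} gives the resulting bounds for $\M_O$ and $H_O$ on $L^p$, $p\ge2$, and Corollary~\ref{cor:subpower} gives a bound that is useful when $D$ grows with $N$.

Our second result goes in the opposite direction. For $\delta=2^{-k}$, $k\ge1$, let $\Omega_\delta$ be the set of directions of the vectors $(1,u)$ with $u\in\delta\Z^{n-1}\cap[0,2]^{n-1}$.

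\begin{theorem}\label{th:lower}
Let $1<p<\infty$ and $N=\#\Omega_\delta$. For all small $\delta$,
\begin{equation}\label{eq:lower}
\|H_{\Omega_\delta}\|_{L^p(\R^n)\to L^{p,\infty}(\R^n)}\ge c_{n,p}(\log N)^{1-\frac1n}.
\end{equation}
\end{theorem}

\subsection{Growth rates for sets of directions}
If $\Omega$ is lacunary of finite order, then $\M_\Omega$ is bounded on $L^p$ for $1<p<\infty$. This is a theorem of Parcet and Rogers \cite{PR}, which followed work of Nagel, Stein and Wainger \cite{NSW} and Carbery \cite{Carb}. The Hilbert transform behaves differently: Karagulyan \cite{Kar} and {\L}aba, Marinelli and Pramanik \cite{LMP} showed that $\|H_O\|_{L^p\to L^p}\gtrsim\sqrt{\log\#O}$ for every $O$. For subsets of a lacunary set this rate is sharp, as proved by Di Plinio and Parissis \cite{DP3} in $\R^3$ and by Accomazzo, Di Plinio and Parissis \cite{ADP} in all dimensions. For general sets one has the comparison
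\begin{equation}\label{eq:hunt}
\|H_O\|_{L^p\to L^p}\lesssim_{p,n}\log(2+\#O)\,\|\M_O\|_{L^p\to L^p},\qquad 1<p<\infty,
\end{equation}
which comes from Hunt's good-$\lambda$ inequality; see \cite{DDP,PR} and the introduction of \cite{DP3}.

Outside the lacunary class, the model result is the planar estimate $\|\M_O\|_{L^2\to L^2}\lesssim\log\#O$ of Katz \cite{Katz}; see also \cite{ASV}. In higher dimensions arbitrary sets give power growth on $L^2$, and the natural substitute for the circle is a curve with finitely many crossings. For smooth curves of this kind C\'ordoba \cite{Cor} obtained a logarithmic bound for tubes of fixed eccentricity. Christ, Duoandikoetxea and Rubio de Francia \cite[Theorem 2]{CDR} proved a logarithmic $L^2$ bound for $H_O$, for arbitrary finite subsets $O$ of a rectifiable finite-crossing curve. They expected an analogous theorem for $\M_O$, and noted that their method covers averages of a single length \cite[p.~202]{CDR}. Later single-length estimates and estimates for $H_O$ are in \cite{DPalg,KP}.

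The closest result to Theorem~\ref{th:main} is the recent one of Di Plinio and Parissis \cite{DPcurves}, whose account of the problem we have followed. They treat all lengths for two classes of curves. For algebraic curves they obtain growth $\exp(c_n\sqrt{\log N})$, using effective cellular preparation. For curves with doubling Frenet curvatures they obtain $N^\varepsilon$. They also explain why the existing arguments based on crossing counts do not reach arbitrary lengths. Theorem~\ref{th:main} removes the algebraic and curvature hypotheses and makes the growth polylogarithmic. For algebraic curves, the dependence on the degree in \cite{DPcurves} is polynomial, and so better than ours.

As for Theorem~\ref{th:lower}, the range $p\le n$ is covered by the familiar radial examples; see \cite[\S2]{DPsurvey}. For $p>n$, the lower bounds we know of are $\sqrt{\log N}$, from \cite{Kar,LMP}, and $(\log N)^{(n-1)/p}$, from products of planar Besicovitch sets. These two obstructions are usually regarded as separate. We show that they can be compounded, and \eqref{eq:lower} exceeds both when $p>n\ge3$.

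\subsection{Techniques of proof}
Suppose that $v=\sum_bc_bv_b$, and that at the frequency $\xi$ there is no cancellation in the sum $\xi\cdot v=\sum_bc_b\,\xi\cdot v_b$. At such frequencies the averages along $v$, of every length, are dominated by the strong maximal function in the directions $v_b$. This is the principle behind \cite{NSW,Carb,PR}, where the basis $(v_b)$ is fixed by a lacunary dissection.

We let the basis depend on $\xi$. Each direction is rescaled to $v/|\xi\cdot v|$, and absence of cancellation becomes membership in a convex hull of rescaled directions. By Auerbach's maximal volume argument this hull is comparable to a parallelepiped. We apply the crossing hypothesis to the \emph{faces of the parallelepiped}, and not to the hyperplane $\xi^\perp$. A close approach of the curve to $\xi^\perp$, which a count of zeros of $\xi\cdot v$ would miss, is thus turned into a true crossing of some other hyperplane.

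The bases are drawn from the endpoints of the dyadic intervals containing a given direction, so only polylogarithmically many are available to it. It remains to show that, for fixed $\xi$, cancellation persists on few dyadic intervals. This is done in Proposition~\ref{prop:count}, by a count in the spirit of the elementary bounds for Davenport--Schinzel sequences \cite{SA}.

For Theorem~\ref{th:lower} we refine the direction in $J$ successive stages, as in Karagulyan's construction \cite{Kar}. At each stage we insert a Besicovitch set of density about $1/J$. Each stage then contributes a constant to the Hilbert transform, while the sum of all stages stays bounded in $L^p$.

\subsection{What remains open}
The exponent in \eqref{eq:main} is surely not optimal. Equispaced directions on a great circle show that it cannot be less than $1$, and we do not know whether $C_{n,D}\log N$ is the true bound. We have no upper bound matching \eqref{eq:lower}. The $L^n$ problem for arbitrary sets of directions and the Lipschitz vector field problem in dimensions $n\ge3$ are not addressed here.

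\subsection{Plan of the article}
Section~\ref{sec:def} fixes notation. Section~\ref{sec:model} reduces $\M_O$ to strong maximal functions of Fourier restrictions of $f$. The overlap of these restrictions is estimated in Section~\ref{sec:count}, and Theorem~\ref{th:main} is deduced in Section~\ref{sec:ao}. Section~\ref{sec:cex} proves Theorem~\ref{th:lower} and can be read independently.

\section{Finite-crossing sets: definitions and notation}\label{sec:def}

Implicit constants depend only on $n$ unless indicated otherwise. An \emph{interval} of indices is a set of consecutive integers.

\subsection{Smooth averages}
Fix a Schwartz function $\varphi\ge0$ on $\R$ that is positive on $[-1,1]$ and satisfies $\operatorname{supp}\widehat\varphi\subset[-1,1]$. Put
\[
A_{v,r}f(x)=\int_\R f(x-rtv)\varphi(t)\dd t,\qquad
\widehat{A_{v,r}f}(\xi)=\widehat\varphi(r\,\xi\cdot v)\widehat f(\xi).
\]
For $f\ge0$ we have $\M_vf\lesssim\sup_{r\in2^\Z}A_{v,r}f$. All suprema in $r$ below are taken over $2^\Z$.

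\subsection{The tree and its landmarks}
Let $O$ be a $D$-crossing set of at most $N$ directions; note that the crossing property passes to subsets. Choose integers $R\ge2$ and $s\ge1$ with $R^s\ge N$. List $O$ in order as $v_0,v_1,\dots,v_{R^s}$, repeating the last element as often as needed. Then
\begin{equation}\label{eq:cross}
\{i:\ell(v_i)>0\}\ \text{ is a union of at most $D$ intervals}
\end{equation}
for every linear functional $\ell$ on $\R^n$.

For $0\le j\le s$, the \emph{nodes} of generation $j$ are the intervals
\[
[kR^{s-j},(k+1)R^{s-j}]\cap\Z,\qquad 0\le k<R^j.
\]
We denote this family by $\mathcal T_j$. A node of generation $j<s$ is the union of its $R$ children, and consecutive children share an endpoint. Nodes of generation $s$ are \emph{leaves}.

The set $L(I)$ of \emph{landmarks} of a node $I$ is defined recursively. For the root it is $\{0,R^s\}$. If $I'$ is a child of $I$, then $L(I')$ consists of $L(I)$ and the endpoints of all children of $I$. Thus siblings have the same landmarks, $L(I)$ contains the endpoints of $I$, and
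\begin{equation}\label{eq:landmarks}
\#L(I)\le jR+2,\qquad I\in\mathcal T_j.
\end{equation}
Landmarks do not depend on the frequency.

\subsection{Active nodes}
We discard the null set of $\xi$ orthogonal to some $v_i$. For any other $\xi$, and any nonempty set $S$ of indices, let
\[
u_i=\frac{v_i}{|\xi\cdot v_i|},\qquad K(S)=\operatorname{conv}\{\pm u_i:i\in S\}.
\]
The dependence of $u_i$ and $K(S)$ on $\xi$ is left out of the notation.

\begin{definition}
A node $I$ is \emph{active} for $\xi$ if $u_i\notin n^2K(L(I))$ for some $i\in I$. It is \emph{terminal} for $\xi$ if it is not active, and is either the root or the child of an active node.
\end{definition}

The parent of an active node is active, since it has more indices and fewer landmarks. A leaf is never active, since both of its indices are landmarks. Therefore
\begin{equation}\label{eq:terminal}
\text{each path from the root to a leaf contains exactly one terminal node.}
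\end{equation}

\section{Model operators}\label{sec:model}

The crossing hypothesis is used only in the following lemma. For a set $B$ of indices such that $(v_b)_{b\in B}$ is linearly independent, write
\[
P(B)=\Big\{\sum_{b\in B}\lambda_bu_b:\ |\lambda_b|\le1\text{ for all }b\in B\Big\}.
\]

\begin{lemma}\label{lem:hull}
Fix $\xi$ and a nonempty set $S$ of indices.
\begin{enumerate}
\item[(i)] There is $B\subset S$ such that $(v_b)_{b\in B}$ is linearly independent and $K(S)\subset P(B)\subset nK(S)$.
\item[(ii)] The set $\{i:u_i\notin nK(S)\}$ can be covered by at most $4nD$ intervals, each disjoint from $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the bases of $\operatorname{span}\{u_i:i\in S\}$ contained in $\{u_i:i\in S\}$, choose one, indexed by $B$, that spans a parallelepiped of maximal volume. By Cramer's rule each $u_i$, $i\in S$, has coordinates of modulus at most $1$ in this basis. Hence $K(S)\subset P(B)$. The inclusion $P(B)\subset nK(S)$ holds because $\#B\le n$.

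For (ii), extend $(u_b)_{b\in B}$ to a basis of $\R^n$ and let $\ell_1,\dots,\ell_n$ be the dual basis. Then
\[
P(B)=\{x:|\ell_k(x)|\le\kappa_k,\ 1\le k\le n\}
\]
with $\kappa_k\in\{0,1\}$. So $u_i\notin P(B)$ exactly when, for some $k$ and some sign $\epsilon$, we have $\epsilon\ell_k(v_i)>\kappa_k|\xi\cdot v_i|$. This is the pair of linear conditions
\[
\epsilon\ell_k(v_i)-\kappa_k\,\xi\cdot v_i>0,\qquad
\epsilon\ell_k(v_i)+\kappa_k\,\xi\cdot v_i>0.
\]
By \eqref{eq:cross} each condition defines a union of at most $D$ intervals, so the pair defines a union of at most $2D$ intervals. There are $2n$ choices of $(k,\epsilon)$. Thus $\{i:u_i\notin P(B)\}$ is a union of at most $4nD$ intervals. By (i), this set is disjoint from $S$ and contains $\{i:u_i\notin nK(S)\}$.
\end{proof}

For $B=\{b_1<\dots<b_k\}$ with $k\le n$, the model operator is
\[
\mathcal M_B=\M_{v_{b_1}}\circ\dots\circ\M_{v_{b_k}}.
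\]
The one-dimensional maximal theorem gives $\|\mathcal M_B\|_{L^2\to L^2}\lesssim1$, uniformly in the vectors.

\begin{lemma}\label{lem:pointwise}
Let $v=\sum_{b\in B}c_bv_b$ with $\#B\le n$. Suppose that $g\in L^2(\R^n)$ and that $\widehat g$ vanishes almost everywhere outside the set
\[
\{\xi:\ |c_b|\,|\xi\cdot v_b|\le n^2|\xi\cdot v|\text{ for all }b\in B\}.
\]
Then $\sup_r|A_{v,r}g|\lesssim\mathcal M_Bg$ almost everywhere.
\end{lemma}

\begin{proof}
Fix a Schwartz function $\Phi$ with $\widehat\Phi=1$ on $[-n^2,n^2]$. If $\xi$ lies in the set above and $\widehat\varphi(r\,\xi\cdot v)\ne0$, then $|rc_b\,\xi\cdot v_b|\le n^2$ for every $b$. We may therefore multiply the symbol of $A_{v,r}$ by $\prod_b\widehat\Phi(rc_b\,\xi\cdot v_b)$ without changing $A_{v,r}g$. In physical space this reads
\[
A_{v,r}g(x)=\int_{\R^B}g\Big(x-r\sum_{b\in B}c_bz_bv_b\Big)\Psi(z)\dd z,\qquad
\Psi(z)=\int_\R\varphi(t)\prod_{b\in B}\Phi(z_b-t)\dd t.
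\]
Since $|\Phi(z_b-t)|\lesssim(1+|t|)^2(1+|z_b|)^{-2}$, we have $|\Psi(z)|\lesssim\prod_b(1+|z_b|)^{-2}$. Integrating in one variable at a time gives the claim. If some $c_b=0$, use that $|h|\le\M_{v_b}h$ almost everywhere.
\end{proof}

For a node $I$, let $B(I,\xi)$ be the basis chosen in the proof of Lemma~\ref{lem:hull} for $S=L(I)$, with ties broken by a fixed ordering of the subsets of $L(I)$. Define
\[
\Gamma_{I,B}=\{\xi:\ I\text{ is terminal for }\xi\text{ and }B(I,\xi)=B\},\qquad
\widehat{f_{I,B}}=\mathbf 1_{\Gamma_{I,B}}\widehat f.
\]
These sets are measurable, because the $u_i$ depend continuously on $\xi$. For fixed $I$ they are pairwise disjoint. By \eqref{eq:landmarks}, at most $(jR+2)^n$ of them are nonempty when $I\in\mathcal T_j$.

\begin{lemma}\label{lem:represent}
For nonnegative $f\in L^2(\R^n)$ we have, almost everywhere,
\[
\M_Of\lesssim\sum_{j=0}^s\ \max_{I\in\mathcal T_j}\ \sum_{B}\mathcal M_Bf_{I,B}.
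\]
\end{lemma}

\begin{proof}
Fix an index $i$, and a path $I_0\supset I_1\supset\dots\supset I_s$ from the root to a leaf containing $i$. By \eqref{eq:terminal}, the sets $\Gamma_{I_j,B}$ partition frequency space up to a null set. Hence $f=\sum_j\sum_Bf_{I_j,B}$.

Let $\xi\in\Gamma_{I_j,B}$. The node $I_j$ is not active, so $u_i\in n^2K(L(I_j))\subset n^2P(B)$. In particular $v_i=\sum_{b\in B}c_bv_b$, where the coefficients are unique and so do not depend on $\xi$. The coordinates of $u_i$ in the basis $(u_b)$ are $c_b|\xi\cdot v_b|/|\xi\cdot v_i|$, and they are at most $n^2$ in modulus. Lemma~\ref{lem:pointwise} now gives
\[
\sup_r|A_{v_i,r}f_{I_j,B}|\lesssim\mathcal M_Bf_{I_j,B}.
\]
Sum over $j$ and $B$, and take the maximum over $i$.
\end{proof}

\section{Counting active nodes}\label{sec:count}

An active node may have several active children, so their number could grow exponentially with the generation. The second part of the next proposition rules this out.

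\begin{proposition}\label{prop:count}
Fix $\xi$, let $a_j$ be the number of active nodes of generation $j$, and put $q=4nD$.
\begin{enumerate}
\item[(i)] For every $R\ge2$ we have $a_j\le q^j$.
\item[(ii)] If $R=2$, then $a_j\le(j+1)^{q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following observation twice. Let $\mathcal F$ be a family of nodes that pairwise meet at most in endpoints, and let $S$ contain the endpoints of all of them. An interval disjoint from $S$ meets at most one member of $\mathcal F$. By Lemma~\ref{lem:hull}(ii), it follows that
\begin{equation}\label{eq:few}
\#\{I\in\mathcal F:\ u_i\notin nK(S)\text{ for some }i\in I\}\le q.
\end{equation}

For (i), apply \eqref{eq:few} to the children of a node, with $S$ their common set of landmarks. This shows that a node has at most $q$ active children.

For (ii), say that a node $J$ \emph{dominates} a node $I$ if $u_i\in nK(L(J))$ for all $i\in I$. Each step of the path from the root to $J$ enters one child and passes by its sibling. The siblings passed by meet at most in endpoints, and all their endpoints lie in $L(J)$. By \eqref{eq:few},
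\begin{equation}\label{eq:dominate}
\text{$J$ dominates all but at most $q$ of the siblings passed by.}
\end{equation}

Next let $I'$ and $I''$ be siblings. We claim that there cannot be both an active node $J'\subset I'$ dominating $I''$ and an active node $J''\subset I''$ dominating $I'$. Suppose there were. The landmarks acquired below $I''$ belong to $I''$, and $L(I'')=L(I')\subset L(J')$. Hence $L(J'')\subset L(J')\cup I''$. As $J'$ dominates $I''$, this gives
\[
K(L(J''))\subset nK(L(J')).
\]
As $J''$ dominates $I'$, every $i\in J'$ satisfies
\[
u_i\in nK(L(J''))\subset n^2K(L(J')).
\]
So $J'$ is not active, a contradiction.

By the claim, in each pair of siblings we can label one as \emph{light}, in such a way that no active node contained in the light one dominates the other. If $J$ is active, every step of its path into a light child passes by a sibling that $J$ does not dominate. By \eqref{eq:dominate} there are at most $q$ such steps. A node of generation $j$ is determined by which of its $j$ steps are light. Therefore
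\[
a_j\le\sum_{k\le q}\binom jk\le(j+1)^q.\qedhere
\]
\end{proof}

\section{An almost orthogonality principle for maximal averages}\label{sec:ao}

\begin{proposition}\label{prop:ao}
Let $A\ge1$. Suppose that, for almost every $\xi$, each generation contains at most $A$ active nodes. Then
\[
\|\M_O\|_{L^2\to L^2}\lesssim(s+1)\,(sR+2)^{\frac n2}\,(RA)^{\frac12}.
\]
\end{proposition}

\begin{proof}
A terminal node is the root or the child of an active node. Hence each generation contains at most $RA$ terminal nodes, that is,
\[
\sum_{I\in\mathcal T_j}\sum_B\mathbf 1_{\Gamma_{I,B}}\le RA\qquad\text{almost everywhere.}
\]
Apply Cauchy--Schwarz in $B$, the $L^2$ bound for $\mathcal M_B$, and Plancherel's theorem. This gives
\[
\Big\|\max_{I\in\mathcal T_j}\sum_B\mathcal M_Bf_{I,B}\Big\|_2^2
\le(sR+2)^n\sum_{I\in\mathcal T_j}\sum_B\|\mathcal M_Bf_{I,B}\|_2^2
\lesssim(sR+2)^nRA\,\|f\|_2^2 .
\]
Now sum over $j$ in Lemma~\ref{lem:represent}.
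\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Take $R=2$ and $s=\lceil\log_2N\rceil$. By Proposition~\ref{prop:count}(ii) we may use $A=(s+1)^{4nD}$ in Proposition~\ref{prop:ao}. We obtain
\[
\|\M_O\|_{L^2\to L^2}\lesssim(s+1)^{1+\frac n2+2nD}\le(2+\log_2N)^{3nD},
\]
because $1+\frac n2\le n\le nD$. \qed

\subsection{Consequences}
Interpolating \eqref{eq:main} with the trivial $L^\infty$ bound, and then using \eqref{eq:hunt}, gives the following.

\begin{corollary}\label{cor:Lp}
Let $O\subset S^{n-1}$ be a $D$-crossing set of $N\ge2$ directions and let $2\le p<\infty$. Then
\[
\|\M_O\|_{L^p\to L^p}\lesssim(2+\log_2N)^{\frac{6nD}p},\qquad
\|H_O\|_{L^p\to L^p}\lesssim_{p,n}(2+\log_2N)^{1+\frac{6nD}p}.
\]
\end{corollary}

A wider tree gives a bound of size $N^{o(1)}$ whenever $D=N^{o(1)}$.

\begin{corollary}\label{cor:subpower}
Let $O\subset S^{n-1}$ be a $D$-crossing set of $N\ge2$ directions. Then
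\[
\|\M_O\|_{L^2\to L^2}\le\exp\Big(C_n\sqrt{\log(2D)\log(2N)}\Big).
\]
\end{corollary}

\begin{proof}
We may assume $D\le N$. With $q=4nD$, take
\[
s=\Big\lceil\sqrt{\log N/\log q}\,\Big\rceil,\qquad R=\lceil N^{1/s}\rceil .
\]
By Proposition~\ref{prop:count}(i) we may use $A=q^s$ in Proposition~\ref{prop:ao}. The logarithms of $s+1$, $R$ and $q^s$ are all $O(\sqrt{\log(2D)\log(2N)})$.
\end{proof}

\section{Quantitative counterexamples for the maximal Hilbert transform}\label{sec:cex}

In this section we prove Theorem~\ref{th:lower}. Put $d=n-1$ and let $m$ be a large even integer. We write $|\cdot|$ for the supremum norm on $\R^d$ and $\T=\R/8\Z$. Both $\T^d$ and $[0,4)\times\T^d$ carry normalized Lebesgue measure, denoted by $\mu$.

\subsection{A single stage}
The building block is a product of planar Besicovitch sets, in an explicit form like that of Keich \cite{Keich}.

\begin{lemma}\label{lem:block}
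There are a set $F\subset[0,1)\times\T^d$, sets $E(\sigma)\subset\T^d$ for $3\le\sigma<4$, and a map
\[
a:[0,4)\times\T^d\to2^{-m}\Z^d\cap[0,1)^d
\]
vanishing outside $F$, with the following properties.
\begin{enumerate}
\item[(i)] $\mu(F)=8^{-d}/4$ and $\mu(E(\sigma))\le(2/m)^d$.
\item[(ii)] If $(\sigma,y)\in F$ and $|b-a(\sigma,y)|\le2^{-m-3}$, then $y+(\sigma'-\sigma)b\in E(\sigma')$ for all $\sigma'\in[3,4)$.
\item[(iii)] Let $Z_\rho$ be the set of $(\sigma,y)$ such that either $\sigma\notin(\rho,4-\rho)$, or $a$ is not constant on the closed box of radius $\rho$ about $(\sigma,y)$. Then $\mu(Z_\rho)\lesssim2^m\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_k=4-2k/m$ for $1\le k\le m$, and consider the lines
\[
\Lambda_\epsilon(\sigma)=\sum_{k=1}^m\epsilon_k2^{-k}(\sigma-t_k),\qquad\epsilon\in\{0,1\}^m.
\]
Their slopes lie in $2^{-m}\Z\cap[0,1)$.

Let $0\le\sigma<1$. The numbers $t_k-\sigma$ lie in $[1,4]$ and decrease with $k$. If $\epsilon$ and $\epsilon'$ first differ at position $k$, then
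\[
|\Lambda_\epsilon(\sigma)-\Lambda_{\epsilon'}(\sigma)|\ge(t_k-\sigma)\Big(2^{-k}-\sum_{k<i\le m}2^{-i}\Big)\ge2^{-m}.
\]
Also $\Lambda_\epsilon(\sigma)\in[-4,0]$. So the open intervals of radius $2^{-m-1}$ about the points $\Lambda_\epsilon(\sigma)$ are disjoint in $\T$. Their union $F_0(\sigma)$ has normalized measure $1/8$.

Let $3\le\sigma<4$, and let $E_0(\sigma)\subset\T$ be the union of the closed intervals of radius $2^{-m}$ about the points $\Lambda_\epsilon(\sigma)$. Choose $k_0\le m/2$ with $|\sigma-t_{k_0}|\le2/m$. The terms with $k\ge k_0$ contribute to $\Lambda_\epsilon(\sigma)$ at most
\[
\sum_{k\ge k_0}2^{-k}\,\frac{2(k-k_0+1)}m\le\frac{8\cdot2^{-k_0}}m
\]
in modulus. There are $2^{k_0-1}$ choices of the earlier digits. Hence $E_0(\sigma)$ has length at most $8/m+2^{k_0-m}\le10/m$, and normalized measure at most $2/m$.

Set $F=\{(\sigma,y):0\le\sigma<1,\ y\in F_0(\sigma)^d\}$ and $E(\sigma)=E_0(\sigma)^d$. On $F$, let the $i$-th coordinate of $a(\sigma,y)$ be the slope of the line whose interval contains $y_i$. Then (i) holds. Property (ii) follows from $2^{-m-1}+4\cdot2^{-m-3}=2^{-m}$. For (iii), note that $a$ is locally constant off $O(2^m)$ pieces of hyperplanes. These are $\sigma=1$ and $y_i=\Lambda_\epsilon(\sigma)\pm2^{-m-1}$, and the latter have slope at most $1$.
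\end{proof}

Define $\psi(\sigma,y)=\mathbf 1_{E(\sigma)}(y)-\mu(E(\sigma))$ for $3\le\sigma<4$, and $\psi(\sigma,y)=0$ for $0\le\sigma<3$. For every $\sigma$,
\begin{equation}\label{eq:psi}
-(2/m)^d\le\psi\le1,\qquad\int_{\T^d}\psi(\sigma,\cdot)\dd\mu=0,\qquad\int_{\T^d}\psi(\sigma,\cdot)^2\dd\mu\le(2/m)^d.
\end{equation}

\subsection{Superposition of stages}
Set
\[
J=m^d,\qquad\eta=2^{-m-4},\qquad r_j=2^{-3m(j-1)},\qquad U=\eta^J\Z^d\cap[0,2]^d.
\]
Let $\alpha_{j,k,w}$ be independent uniform random points of $\T^d$, indexed by $1\le j\le J$, integers $0\le k<1/r_j$, and $w\in U$. We call $j$ the stage of $\alpha_{j,k,w}$.

Write $x=(x_1,z)\in[0,4)\times\R^d$. Define the integer $k_j(x)$ and the number $\sigma_j(x)\in[0,4)$ by $x_1=r_j(4k_j(x)+\sigma_j(x))$. Starting from $w_0=0$, define recursively
\begin{align*}
y_j(x)&=\frac{z-x_1w_{j-1}(x)}{\eta^{j-1}r_j}+\alpha_{j,k_j(x),w_{j-1}(x)}\in\T^d,\\
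w_j(x)&=w_{j-1}(x)+\eta^{j-1}a(\sigma_j(x),y_j(x)).
\end{align*}
Every $w_j(x)$ lies in $U$. The selected slope $u(x)=w_J(x)$ satisfies
\begin{equation}\label{eq:tail}
\Big|\frac{u(x)-w_{j-1}(x)}{\eta^{j-1}}-a(\sigma_j(x),y_j(x))\Big|\le2\eta=2^{-m-3}.
\end{equation}
Let $f=\sum_{j=1}^Jf_j$, where $f_j(x)=\psi(\sigma_j(x),y_j(x))$ on the box $[0,4)\times[-8,9]^d$ and $f_j=0$ elsewhere.

For fixed $x$, the point $y_j(x)$ is uniform conditionally on the stages before $j$. We use \eqref{eq:psi} and the inequality $e^t\le1+t+t^2$ for $|t|\le1$. Conditioning on one stage at a time gives
\[
\E e^{\pm f(x)}\le\big(1+(2/m)^d\big)^J\le e^{2^d}.
\]
Since $f$ is supported in a fixed box, it follows that
\begin{equation}\label{eq:norm}
\E\|f\|_{L^p}\lesssim_{p,n}1.
\end{equation}

\subsection{The contribution of each stage}
Let $Q=[0,4)\times[0,1]^d$ and $0<\tau<r_J$. For $x\in Q$ put
\[
x^t=x+t(1,u(x)),\qquad h_j(x)=\int_{|t|>\tau}f_j(x^t)\frac{\mathrm dt}t .
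\]
As long as the first coordinate of $x^t$ lies in $[0,4)$, the others lie in $[-8,9]$. So the cutoff in $z$ has no effect on these integrals.

\begin{lemma}\label{lem:stage}
If $m$ is large enough in terms of $n$, then $\E\int_Qh_j\dd x\gtrsim1$, uniformly in $j$ and $\tau$.
\end{lemma}

\begin{proof}
Fix $x\in Q$ and abbreviate $\sigma=\sigma_j(x)$, $y=y_j(x)$, $k=k_j(x)$ and $w=w_{j-1}(x)$. Observe that the function $w_{j-1}(\cdot)$ depends only on the stages before $j$.

Suppose first that $\sigma\ge1$. Then $w_j(x)=w$, so $u(x)$ and the points $x^t$ do not depend on the variables of stage $j$. Averaging over these variables and using \eqref{eq:psi} gives $\E h_j(x)=0$.

Suppose now that $\sigma<1$. Condition on $\alpha_{j,k,w}$ and on all variables outside stage $j$. This determines $u(x)$, the points $x^t$, and their labels $(k_j(x^t),w_{j-1}(x^t))$. A point $x^t$ whose label differs from $(k,w)$ uses an independent variable $\alpha$. By \eqref{eq:psi} it contributes zero to the conditional expectation of $h_j(x)$. Substituting $t=(\sigma'-\sigma)r_j$ in the remaining part, we find that this conditional expectation equals
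\begin{equation}\label{eq:own}
\int_{W}\psi\big(\sigma',y+(\sigma'-\sigma)b\big)\frac{\mathrm d\sigma'}{\sigma'-\sigma},\qquad b=\frac{u(x)-w}{\eta^{j-1}}.
\end{equation}
Here $W$ is the set of $\sigma'\in[3,4)$ for which $w_{j-1}(x^t)=w$. The denominator lies between $2$ and $4$, so \eqref{eq:own} is always at least $-(2/m)^d$.

Let $G$ be the event that $(\sigma,y)\in F$ and
\[
(\sigma_i(x),y_i(x))\notin Z_{8r_j/r_i}\qquad\text{for all }i<j.
\]
We claim that on $G$ we have $w_i(x^t)=w_i(x)$ for all $i<j$ and $0\le t\le4r_j$. This is clear for $i=0$; assume it for $i-1$. Then $k_i(x^t)=k_i(x)$, and $\sigma_i$ changes by at most $4r_j/r_i$. By \eqref{eq:tail}, $y_i$ changes by at most
\[
\frac{t\,|u(x)-w_{i-1}(x)|}{\eta^{i-1}r_i}\le\frac{8r_j}{r_i}.
\]
By the definition of $Z_\rho$ the value of $a$ is unchanged, which proves the claim.

On $G$ we therefore have $W=[3,4)$. Lemma~\ref{lem:block}(ii) and \eqref{eq:tail} then show that \eqref{eq:own} is at least $\frac14-(2/m)^d$.

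Finally, choose $x$ uniformly at random in $Q$. Each pair $(\sigma_i(x),y_i(x))$ is then uniform in $[0,4)\times\T^d$. By Lemma~\ref{lem:block}(i) and (iii),
\[
\mathbb P(G)\ge\frac{8^{-d}}4-C\sum_{i<j}2^m2^{-3m(j-i)}\ge\frac{8^{-d}}4-C'2^{-2m}.
\]
So the average of $\E h_j$ over $Q$ is at least $\frac14\mathbb P(G)-(2/m)^d$. For large $m$ this is bounded below by a positive constant.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}
Let $\delta=2^{-\nu}$ with $\nu$ large, and let $m$ be the largest even integer with $(m+4)m^d\le\nu$. Then $U\subset\delta\Z^d\cap[0,2]^d$, and
\[
J=m^d\sim\nu^{\frac d{d+1}}\sim(\log N)^{1-\frac1n}.
\]
Sum Lemma~\ref{lem:stage} over $j$ and let $\tau\to0$. The limit is justified as follows. The set $U$ is finite, the function $f$ is bounded by $J$ and supported in a fixed box, and truncated Hilbert transforms are uniformly bounded and converge on $L^2$. We obtain
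\[
\E\int_QH_{\Omega_\delta}f\dd x\ge\E\int_QH_{(1,u(x))}f(x)\dd x\gtrsim J.
\]
On the other hand $p>1$, so
\[
\int_QH_{\Omega_\delta}f\dd x\lesssim_{p,n}\|H_{\Omega_\delta}\|_{L^p\to L^{p,\infty}}\|f\|_{L^p}.
\]
Taking expectations and using \eqref{eq:norm} proves \eqref{eq:lower}. \qed

\end{document}
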